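\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\T{\mathbb T}
\def\E{\mathbf E}
\def\dif{\mathrm d}
\def\eps{\varepsilon}
\def\p{\partial}
\def\SU{\mathrm{SU}}
\def\Cov{\operatorname{Cov}}
\def\<{\langle}
\def\>{\rangle}
\def\Wick#1{{:}\,#1\,{:}}

\begin{document}

\title[Mass generation at every coupling]{An integration by parts approach to non-abelian $\Phi^4_2$ and sigma models: mass generation at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long distance behavior of the $N$-component $\Phi^4_2$ model. For all $N\ge3$, all couplings and either sign of the bare mass term, we prove that the two-point function decays exponentially. For $N=3,4$ we obtain a unique vacuum and a full mass gap. The first result is an instance of a general theorem: in two dimensions, observables charged under a compact semisimple symmetry group have exponentially decaying correlations. We prove this for vector-valued $P(\Phi)_2$ models and for all finite range lattice spin systems with bounded smooth interactions, including the principal chiral, $\mathbb{CP}^{N-1}$ and frustrated Heisenberg models. Its proof rests on Dyson--Schwinger equations and an expansion in background gauge fields, and uses no ferromagnetic inequalities.
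\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Perturbation theory describes a super-renormalizable quantum field theory well at short distances, but it can be qualitatively wrong at long distances. A standard example is the $N$-component $\Phi^4_2$ model, or linear sigma model,
\begin{equation}\label{eq:model}
\dif\nu\propto\exp\Big(-\int_{\R^2}\Wick{P(\Phi)}\,\dif x\Big)\dif\mu,\qquad
P(\Phi)=\frac\lambda4|\Phi|^4+\frac\sigma2|\Phi|^2 .
\end{equation}
Here $\lambda>0$, $\sigma\in\R$, and $\mu$ is the $\R^N$-valued free field with covariance $(1-\Delta)^{-1}$. For very negative $\sigma$ the potential is minimal on a sphere, and the expansion around a minimum contains $N-1$ massless Goldstone fields. For $N=2$ one expects power law decay of correlations in this regime. For $N\ge3$, Polyakov \cite{Pol75} predicted that the interaction of the Goldstone fields generates a mass which is invisible at every order of the expansion. The same prediction is made for other non-abelian symmetries, notably for the principal chiral and $\mathbb{CP}^{N-1}$ models.

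Shen, Zhu and Zhu \cite{SZZ23} combined integration by parts (IBP), i.e.\ Dyson--Schwinger equations, with uniform SPDE estimates. This controls the perturbative remainder and the short distance behavior of $\Phi^4_2$ at all couplings. They observed that their method extends to $N$ components, and that it does not seem to yield cluster properties. Clustering at weak coupling around a single minimum goes back to Glimm--Jaffe--Spencer \cite{GJS74}. See Duch--Gubinelli \cite{DG26} for a recent SPDE approach to a fractional model at high temperature. Large $N$ results for linear and nonlinear sigma models include \cite{Kup80,Kop99,SSZZ22,DS26}.

At arbitrary coupling, the general theory gives absence of symmetry breaking \cite{MW66,Col73,DS75} and power law upper bounds \cite{MS77,ISV02}. It does not distinguish abelian from non-abelian groups. The closest earlier result is a recent preprint of OpenAI \cite{OAI26a}. It proves exponential decay at every temperature for the nearest neighbor ferromagnetic $O(N)$ model on $\Z^2$, $N\ge3$. Exact mass asymptotics for the $O(4)$ lattice model are given in \cite{OAI26b}.

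In this paper we show that the non-abelian symmetry alone forces mass generation, both in the continuum and on the lattice. Let $G$ be a compact connected semisimple Lie group acting on the field. We call an observable $F$ \emph{charged} if
$$\int_G F(\gamma\Phi)\,\dif\gamma=0 .$$

For the continuum models, let $G\subset \mathrm{SO}(N)$. Let $P$ be a $G$-invariant real polynomial on $\R^N$ of degree $d\ge2$ whose homogeneous part of top degree is strictly positive away from $0$. For $M\in16\N$ let $\mu_M$ be the free field on the torus $\T_M=(\R/M\Z)^2$, and set
$$\dif\nu_M\propto\exp\Big(-\int_{\T_M}\Wick{P(\Phi)}\,\dif x\Big)\dif\mu_M .$$
Wick products refer to the free field on the plane. The family $(\nu_M)$ is tight (Lemma \ref{lem:exp}), and $\nu$ denotes any accumulation point. It is translation invariant and reflection positive, so it has an Osterwalder--Schrader Hilbert space and Hamiltonian. Distances between positions are taken in the supremum norm.

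\begin{theorem}\label{th:main}
There is $m>0$, depending only on $P$ and $G$, with the following property. Let $r\le R\le M/2$. If $F$ is charged and localized in $[-r,r]^2$, and $F'$ is localized outside $(-R,R)^2$, then
\begin{equation}\label{eq:main}
\Big|\int FF'\,\dif\nu_M\Big|\le C_re^{-mR}\|F\|_{L^4(\nu_M)}\|F'\|_{L^4(\nu_M)},
\end{equation}
with $C_r$ independent of $M,R,F,F'$. The Hamiltonian of $\nu$ is at least $m$ on the orthogonal complement of the $G$-invariant vectors.

In particular, for the model \eqref{eq:model} with any $N\ge3$, $\lambda>0$ and $\sigma\in\R$, and for $f\in C_c^\infty(\R^2)$,
$$\Big|\int\Phi(f)\cdot\Phi(f(\cdot-x))\,\dif\nu\Big|\le C_fe^{-m|x|}.$$
\end{theorem}

The theorem also covers matrix models, such as $P(\Phi)=\lambda\operatorname{tr}\Phi^4+\sigma\operatorname{tr}\Phi^2$ on traceless Hermitian matrices. For three or four components, classical correlation inequalities extend the conclusion to all observables.

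\begin{theorem}\label{th:gap}
Consider \eqref{eq:model} with $N\in\{3,4\}$, $\lambda>0$ and $\sigma\in\R$. Let $F,F'$ be polynomials in the variables $\Phi_i(f)$, $f\in C_c^\infty(\R^2)$, and let $F'_x$ be the translate of $F'$ by $x$. Then
$$|\Cov_\nu(F,F'_x)|\le C_{F,F'}\,e^{-m|x|/2}.$$
Thus $0$ is a simple eigenvalue of the Hamiltonian, and the rest of the spectrum lies in $[m/2,\infty)$.
\end{theorem}

Our second goal is the corresponding theorem on the lattice. Let the spins $\sigma_x$, $x\in\Z^2$, take values in a probability space with a measurable, measure preserving action of $G$. Let $H=\sum_xh_x$, where $h_x$ is a bounded function of $(\sigma_y)_{|y-x|\le\rho}$ that is invariant under the simultaneous action of $G$. We assume neither translation invariance nor any sign condition. Write $\Lambda_R=[-R,R]^2\cap\Z^2$.

\begin{theorem}\label{th:lattice}
Suppose that for all $x$ and all configurations, the map $(g_y)\mapsto h_x((g_y\sigma_y)_y)$ is $C^2$, with first and second derivatives bounded by $\beta\ge1$. Then for every bounded charged function $F$ of the spins in $\Lambda_r$, and every boundary condition outside $\Lambda_R$, the Gibbs expectation in $\Lambda_R$ satisfies
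$$|\E_{\Lambda_R}F|\le Ce^{-mR}\|F\|_\infty,\qquad m=\exp(-C_0\beta^{10}).$$
Here $C_0$ depends only on $G$ and $\rho$, and $C$ only on $G,\rho,\beta,r$.
\end{theorem}

Theorem \ref{th:lattice} contains the decay theorem of \cite{OAI26a}. It applies at every positive temperature to the principal chiral models, to the $\mathbb{CP}^{N-1}$ ($N\ge2$) and $\mathbb{RP}^{N-1}$ ($N\ge3$) models, and to Heisenberg models with bounded couplings of arbitrary signs.

\begin{remark}
The conclusion fails for the abelian group $\mathrm{SO}(2)$ \cite{FS81}, and it fails in three dimensions \cite{FSS76}. In this generality it cannot hold for invariant observables, since one may add a decoupled critical Ising model on which $G$ acts trivially.
\end{remark}

Let us describe the method. In a phase with a positive spin stiffness $\Upsilon$, the free energy responds to a slowly varying gauge field $B$ by $\frac12\Upsilon\|B^\perp\|^2$, where $B^\perp$ is the transverse part of $B$. We integrate by parts along a local rotation about one axis, whose angle is an average of the current of a \emph{second} axis. This bounds the response to $B$, up to a small error, by an isotropic average of the responses to the modulated fields $e^{ip\cdot x}B$. On average half of such a field is pure gauge. Hence the stiffness contracts by a fixed factor as the scale grows, and it tends to zero (Section \ref{sec:ibp}). A gauge field with small curvature then has almost no effect. This supplies the small parameter for a percolation-type expansion, which gives exponential decay (Section \ref{sec:exp}).

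In the continuum the bare stiffness is infinite. We avoid this problem by rotating an underlying white noise instead of the field (Section \ref{sec:unif}).

Several ingredients are classical. Local Ward identities were used to bound correlations by Aizenman--Simon \cite{AS80}. Cutoffs of small Dirichlet energy underlie \cite{DS75,MS77}. Formula \eqref{eq:var} is the Bochner--Skorokhod identity, and the spreading of flux is in the spirit of Mack--Petkova \cite{MP80}. We know \cite{OAI26a,OAI26b} only through their statements. We use neither, and we claim no priority for exploiting non-commuting rotations in the $O(N)$ model.

Some questions remain open here. The predicted mass is $e^{-c\beta}$, so the exponent in Theorem \ref{th:lattice} should not be optimal. We do not prove Theorem \ref{th:gap} for $N\ge5$, nor that the accumulation point $\nu$ is unique.

\section{Uniform estimates via a white noise representation}\label{sec:unif}

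In this section we rewrite $\nu_M$ as a finite range lattice system and bound the size of its interaction. Constants may depend on $P$ and $G$, but not on $M$.

Until Section \ref{sec:proofs} the group is $\SU(2)$, acting through a fixed homomorphism into $G$. Fix a basis of its Lie algebra with $[\tau_a,\tau_b]=\tau_c$ for cyclic $(a,b,c)$. For a function of variables $g_y\in\SU(2)$, let $\p^a_y$ be the derivative along $g_y\mapsto e^{t\tau_a}g_y$. Put $\Box_x=x+\{0,1\}^2$.

Let $\xi$ be $\R^N$-valued white noise on $\T_M$, with law $\mathbf P$. For a lattice point $x$, let $\xi_x$ be its restriction to $x+[-\frac12,\frac12)^2$. We identify $\xi_x$ with its sequence of $\R^N$-valued coefficients in an orthonormal basis. The maps $\xi\mapsto g\xi=(g_x\xi_x)_x$ preserve $\mathbf P$. By a Wiener polynomial we mean a finite sum of multiple Wiener integrals with $L^2$ kernels.

\begin{lemma}\label{lem:rep}
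There is a kernel $\Gamma$, supported in the disc of radius $1/4$, such that $\nu_M$ is the law of $\Gamma*\xi$ under the probability measure proportional to $\exp(-\sum_xh_x(\xi))\,\dif\mathbf P$. Here $h_x$ depends only on $(\xi_y)_{y\in\Box_x}$. For each $g$, almost surely,
\begin{equation}\label{eq:finite}
h_x(g\xi)=\sum_{i=1}^Ip_i\big((g_y)_{y\in\Box_x}\big)\,Y_{x,i}(\xi).
\end{equation}
The functions $p_i$ are smooth and invariant under simultaneous left multiplication. The $Y_{x,i}$ are translates of Wiener polynomials of degree at most $d$ in $(\xi_y)_{y\in\Box_0}$. None of these objects depends on $M$.
\end{lemma}

\begin{proof}
Let $\hat\Gamma$ be the convolution of $(1+|p|^2)^{-1/2}$ with a radial Schwartz probability density whose Fourier transform is supported in the disc of radius $1/4$. Then $\hat\Gamma$ is a strictly positive elliptic symbol of order $-1$, and
$$\hat q(p):=(1+|p|^2)\hat\Gamma(p)^2-1=O((1+|p|^2)^{-1}).$$
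So $q$ is an $L^2$ function supported in the disc of radius $1/2$.

Under $\mu_M$, the field $\xi=\Gamma^{-1}\Phi$ is Gaussian with covariance $(1+q*)^{-1}$. Since $q*$ is Hilbert--Schmidt on the torus, this law has a density proportional to $\exp(-\frac12\Wick{\<\xi,q*\xi\>})$ with respect to $\mathbf P$. We may therefore take
$$h_x(\xi)=\int_{x+[0,1]^2}\Big(\Wick{P(\Gamma*\xi)(z)}+\frac12\int q(z-z')\Wick{\xi(z)\cdot\xi(z')}\,\dif z'\Big)\dif z .$$
The first Wick product refers to $(1-\Delta)^{-1}$, whose kernel differs from $\Gamma*\Gamma$ by a continuous function. Hence $h_x$ is a Wiener polynomial of degree at most $d$. It is invariant under simultaneous rotations.

Split each kernel of $h_x$ according to cells and components. Then $h_x(g\,\cdot)$ is a linear combination of finitely many multiple integrals, which have the same scalar kernels and arbitrary component indices. The coefficients are polynomials in the matrix entries of the $g_y$. Choosing a basis $(Y_{x,i})$ of the span of these integrals gives \eqref{eq:finite}. The invariance of the $p_i$ follows from uniqueness of the coefficients.
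\end{proof}

We also write $\nu_M$ for the measure on $\xi$. Set $W_x=C\sum_i|Y_{x,i}(\xi)|$, with $C$ so large that $W_x$ bounds the first and second derivatives in $g$ of the right side of \eqref{eq:finite}.

We use two standard facts; see \cite{GRS76,FS77,FILS78,GJ87}. Tile $\T_M$ by $J$ squares of side $8$, and let $F_i\ge0$ be a function of $\Phi$ localized in the $i$-th square.
\begin{itemize}
\item \emph{Chessboard estimate.} We have $\int\prod_iF_i\,\dif\nu_M\le\prod_i\mathfrak z(F_i)$. Here $\mathfrak z(F)^J$ is the $\nu_M$-expectation of the product of the $J$ reflected copies of $F$.
\item \emph{Checkerboard and Nelson estimates.} We have $\int\prod_iF_i\,\dif\mu_M\le\prod_i\|F_i\|_{L^{p_0}(\mu_M)}$ for some $p_0<\infty$ independent of $M$. The Boltzmann factor of one square is bounded in every $L^p(\mu_M)$, $p<\infty$, uniformly in $M$.
\end{itemize}
By the Cauchy--Schwarz inequality, and Jensen's inequality for the partition function, these give
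\begin{equation}\label{eq:z}
\mathfrak z(F)\le C\|F\|_{L^{2p_0}(\mu_M)}.
\end{equation}

\begin{lemma}\label{lem:exp}
Let $\varsigma=1/(2d)$. For every set $S$ of lattice points of $\T_M$,
$$\int\exp\Big(\sum_{x\in S}W_x^\varsigma\Big)\dif\nu_M\le e^{C|S|}.$$
Moreover, local $H^{-1}$ norms of $\Phi$ have exponential moments bounded uniformly in $M$.
\end{lemma}

\begin{proof}
We first dominate $W_x$ by local functions of $\Phi$. The kernel of $\Gamma^{-1}$ is the sum of a distribution supported in the unit disc and a Schwartz function. Write $\xi=\xi^0+\xi^1$ accordingly.

Under $\mu_M$, both $\xi$ and $\xi^0$ have covariance symbols $1+O((1+|p|^2)^{-1})$. On a bounded set, these covariances therefore differ from the identity by operators of bounded Hilbert--Schmidt norm. Change the Wick ordering accordingly. This shows that $Y_{x,i}$ and its Malliavin derivatives $D^jY_{x,i}$ can be evaluated at either field, and that the results depend continuously on the $L^2$ kernels, in $L^2(\mu_M)$ and uniformly in $M$. Taylor's formula for cylindrical polynomials thus passes to the limit and gives
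$$|Y_{x,i}(\xi)|\le\sum_{j\le d}\|D^jY_{x,i}(\xi^0)\|_{\rm HS}\,\|\xi^1\|^j_{L^2(x+[-2,2]^2)}.$$

Let $(\chi_y)$ be a smooth partition of unity by lattice translates, with $\chi_y$ supported in $y+[-1,1]^2$. Put
$$T_y=\Big(1+\sum_{i,j}\|D^jY_{y,i}(\xi^0)\|_{\rm HS}^2+\|\chi_y\Phi\|_{H^{-1}}^{2d}\Big)^{\varsigma}.$$
The variable $T_y$ is localized within distance $4$ of $y$. By hypercontractivity it has Gaussian tails under $\mu_M$. Since the kernel defining $\xi^1$ is Schwartz,
$$W_x^\varsigma\le C\sum_y(1+|x-y|)^{-3}T_y .$$
Hence $\sum_{x\in S}W_x^\varsigma\le\sum_yt_yT_y$, where $0\le t_y\le C$ and $\sum_yt_y\le C|S|$.

The function $t\mapsto\log\mathfrak z(e^{tT_y})$ is convex and vanishes at $0$. By \eqref{eq:z} it is at most $Ct$ on any fixed interval $[0,t_0]$. Now apply H\"older's inequality over the $64$ cosets of $8\Z^2$, and the chessboard estimate to each coset. This gives $\int e^{\sum t_yT_y}\dif\nu_M\le e^{C\sum t_y}$, which proves both claims.
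\end{proof}

For $s\in\N$, an \emph{$s$-square} is a set $sx+\{0,\dots,s-1\}^2$ with $x\in\Z^2$. Given $\beta\ge1$, we call it \emph{light} if the sum of the $W_y$ over it is at most $\beta s^2$, and \emph{heavy} otherwise.

\begin{corollary}\label{cor:heavy}
There is $\beta\ge1$ such that for all $s$ and $k$, any $k$ disjoint $s$-squares in $\T_M$ are all heavy with $\nu_M$-probability at most $e^{-ks^\varsigma}$.
\end{corollary}

\begin{proof}
Let $v=s^2$, and note that $\sum_{j\le v}j^{-1/2}\le2\sqrt v$. So for some $j$, a heavy square contains $j$ sites at which $W_x\ge\frac\beta2\sqrt{v/j}$. Sum over these sets of sites in each square and use Lemma \ref{lem:exp}. The probability is then at most the $k$-th power of
$$\sum_{j=1}^v\Big(\frac{ev}j\Big)^j\exp\Big(Cj-j\,(\beta/2)^\varsigma(v/j)^{\varsigma/2}\Big).$$
For large $\beta$, the $j$-th term is at most $\exp(-2j(v/j)^{\varsigma/2})\le e^{-j}e^{-s^\varsigma}$.
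\end{proof}

\section{Integration by parts and stiffness}\label{sec:ibp}

In this section and the next, the spins are $g_x\in\SU(2)$ and $H=\sum_xh_x$. Each $h_x$ is a $C^2$ function of $(g_y)_{y\in\Box_x}$ that is invariant under simultaneous left multiplication and satisfies
$$|\p_y^ah_x|\le W_x,\qquad|\p^a_y\p^b_zh_x|\le W_x .$$
The numbers $W_x$ are deterministic. For finite $D\subset\Z^2$, let $\E_D$ be the expectation with weight $e^{-H}\prod_{x\in D}\dif g_x$, the spins outside $D$ being fixed arbitrarily. Unmarked constants $C$ are absolute.

Throughout this section we assume that \emph{all $s$-squares are light}.

\subsection{Currents and Ward identities}

A gauge field assigns $U_{xy}=U_{yx}^{-1}\in\SU(2)$ to each pair of nearest neighbors. For an edge $e=(x,x+e_i)$ write $x_e=x$ and $U_e=U_{x,i}$. Define
$$H^U=\sum_xh_x\big(g_x,\ U_{x,1}g_{x+e_1},\ U_{x,2}g_{x+e_2},\ U_{x,1}U_{x+e_1,2}\,g_{x+e_1+e_2}\big).$$
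For $\gamma:\Z^2\to\SU(2)$ and $U^\gamma_{xy}=\gamma_xU_{xy}\gamma_y^{-1}$, the invariance of $h_x$ gives
\begin{equation}\label{eq:gauge}
H^{U^\gamma}(\gamma g)=H^U(g).
\end{equation}

A \emph{form} is a finitely supported real function $B$ on the edges $(x,x+e_i)$. We also view it as a map $\Z^2\to\R^2$. We write $\|B\|$ for the $\ell^2$ norm, $\nabla B$ for the discrete gradient, and $(\dif u)_{x,i}=u(x+e_i)-u(x)$.

Take $U_e=e^{tB_e\tau_a}$. The first derivative of $H^U$ at $t=0$ is the \emph{current} $j^a(B)=\sum_eB_ej^a_e$. The second derivative defines a symmetric bilinear form $k^a(B,B)$. With $X^a_u=\sum_yu(y)\p_y^a$, identity \eqref{eq:gauge} yields
\begin{equation}\label{eq:XH}
X_u^aH=j^a(\dif u),\qquad X_u^aj^a(B)=k^a(\dif u,B).
\end{equation}
Put $W_e=W_{x_e}+W_{x_e-e_1}$ and $\|B\|_W^2=\sum_eW_e|B_e|^2$. Then
$$|j_e^a|+|\p_y^bj_e^a|\le CW_e,\qquad \sum_{e,e'}|k^a_{ee'}B_eB_{e'}|\le C\|B\|_W^2 .$$
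The current $j^a_e$ involves only spins within distance $1$ of $x_e$. It transforms as a vector: for cyclic $(a,b,c)$,
\begin{equation}\label{eq:vector}
\sum_y\p^b_yj_e^a=j_e^c,\qquad\sum_y\p_y^bj^c_e=-j^a_e .
\end{equation}

Fix $D$ and the boundary spins, and write $\<\cdot\>=\E_D$. For $u$ supported in $D$, the IBP formula is
\begin{equation}\label{eq:ibp}
\<X^a_uF\>=\<F\,X^a_uH\>.
\end{equation}
Define
$$\mathcal J(B)=\sum_a\<j^a(B)^2\>,\qquad\mathcal K(B)=\sum_a\<k^a(B,B)\>,\qquad Q=\mathcal J-\mathcal K .$$
The form $-Q$ plays the role of the stiffness. For complex $B$ we add the values on the real and imaginary parts. By \eqref{eq:XH} and \eqref{eq:ibp},
\begin{equation}\label{eq:null}
Q(B-\dif u)=Q(B)\qquad\text{for $u$ supported in $D$.}
\end{equation}

We need two bounds on weighted sums. For a function $V$ on $\R^2$, put $\nabla_zV(x)=V(x+z)-V(x)$ and
$$[V]^2=\sum_eW_e\max_{z\in\Lambda_1}|\nabla_zV(x_e)|^2.$$
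For all forms $B$ and all $V\in C_c^\infty(\R^2)$,
\begin{equation}\label{eq:weights}
\|B\|_W^2\le C\beta\big(\|B\|^2+s^4\|\nabla B\|^2\big),\qquad
[V]^2\le C\beta\int\big(|\nabla V|^2+s^4|\nabla^3V|^2\big).
\end{equation}
Indeed, the weights in one $s$-square sum to at most $C\beta s^2$. On that square we have $\max|B|^2\le Cs^{-2}\sum|B|^2+Cs\sum|\nabla B|^2$. The second bound uses the embedding $H^2\subset L^\infty$ at scale $s$ in the same way.

\subsection{The main inequality}

The following cutoff function is constructed in Appendix \ref{app}.

\begin{lemma}\label{lem:cutoff}
Let $0<\alpha\le1/4$, $0<\delta\le1/2$ and $\ell\ge s\delta^{-2}$. There is a smooth real radial function $\theta$, supported in the disc of radius $\ell$, such that
$$\psi(x):=2\theta(x)-\theta(x)^2=\int e^{ip\cdot x}\,\mathfrak m(\dif p)$$
for a positive rotation invariant measure $\mathfrak m$. Moreover,
\begin{gather}
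\mathfrak m(\R^2)=1-\delta^{2\alpha},\qquad\int|p|^2\dif\mathfrak m\le\frac C{\delta\ell^2},\qquad\mathfrak m(|p|\le t/\ell)\le Ct^2\quad(t>0),\label{eq:m}\\
(|p|^2+s^4|p|^6)\big(|\hat\theta(p)|^2+|\widehat{\theta^2}(p)|^2\big)\le C\alpha\,\hat\psi(p).\label{eq:dom}
\end{gather}
\end{lemma}

From now on $\eps>0$ is smaller than an absolute constant, and
\begin{equation}\label{eq:param}
\alpha=\eps^2/\beta,\qquad\delta=\eps^{1/(2\alpha)}\le\eps^2 .
\end{equation}
For $p\in\R^2$ let $B^p_e=e^{ip\cdot x_e}B_e$.

\begin{proposition}\label{prop:key}
There is an absolute constant $C_1$ such that, if $\ell\ge s\delta^{-2}$ and $B$ is supported at distance more than $\ell+2$ from $D^c$, then
$$Q(B)\ge(1-C_1\eps)\int Q(B^p)\,\mathfrak m(\dif p)-C\eps\|B\|_W^2 .$$
\end{proposition}

\begin{proof}
Put $O^a_e=B_ej^a_e$ and $\theta_{ee'}=\theta(x_e-x_{e'})$, and define
$$\Psi=\sum_a\sum_{e,e'}\psi(x_e-x_{e'})\<O^a_eO^a_{e'}\>=\int\mathcal J(B^p)\,\dif\mathfrak m\ \ge0 .$$
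Introduce the random functions
$$V^a=\sum_eO_e^a\,\theta(\cdot-x_e),\qquad \tilde V^a=\sum_eO^a_e\,\theta^2(\cdot-x_e).$$
By \eqref{eq:weights}, Plancherel's theorem and \eqref{eq:dom},
\begin{equation}\label{eq:V}
\<[V^a]^2\>+\<[\tilde V^a]^2\>\le C\eps^2\Psi,\qquad[\theta(\cdot-x)]^2\le C\eps^2\quad\text{for all }x .
\end{equation}

\textbf{Step 1. Integration by parts.}
Fix a cyclic triple $(a,b,c)$. The vector fields $X_e=X^b_{\theta(\cdot-x_e)}$ commute with each other. Set
$$\Xi=\sum_e\big(O_e^a\,X_eH-X_eO^a_e\big).$$
By \eqref{eq:ibp}, $\<\Xi F\>=\sum_e\<O^a_e\,X_eF\>$. Take $F=\Xi$ and integrate by parts once more. This gives
\begin{equation}\label{eq:var}
\<\Xi^2\>=\sum_{e,e'}\<O_e^aO^a_{e'}\,X_eX_{e'}H\>+\sum_{e,e'}\<(X_{e'}O_e^a)(X_eO^a_{e'})\>.
\end{equation}
The computation applies to smooth $O^a_e$. Both sides are continuous in the $C^1$ norm of $O^a_e$, so \eqref{eq:var} holds in our setting. We shall expand the inequality
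\begin{equation}\label{eq:square}
0\le\<(\Xi+j^c(B))^2\>.
\end{equation}

\textbf{Step 2. Estimate of each term.}
By \eqref{eq:XH}, the first sum in \eqref{eq:var} equals $\<k^b(\dif V^a,\dif V^a)\>$. By \eqref{eq:V} it is at most $C\eps^2\Psi$.

For the second sum, \eqref{eq:vector} gives
$$X_{e'}O_e^a=\theta_{ee'}O_e^c+B_er_{ee'},\qquad r_{ee'}=\sum_{z\in\Lambda_1}\nabla_z\theta(x_e-x_{e'})\,\p^b_{x_e+z}j^a_e .$$
Let $\omega_{ee'}=\max_{z\in\Lambda_1}|\nabla_z\theta(x_e-x_{e'})|$. This is symmetric in $e,e'$, and $|r_{ee'}|\le CW_e\omega_{ee'}$. The last bound in \eqref{eq:V} implies
\begin{equation}\label{eq:omega}
\sum_{e,e'}W_eW_{e'}|B_eB_{e'}|\,\omega_{ee'}^2\le C\eps^2\|B\|_W^2 .
\end{equation}
This controls the terms quadratic in $r$. For the terms linear in $r$, use the identity $2\theta\nabla_z\theta=\nabla_z(\theta^2)-(\nabla_z\theta)^2$ to write
$$2\sum_{e,e'}B_er_{ee'}\theta_{ee'}O^c_{e'}=\sum_{e,z}B_e\,(\p^b_{x_e+z}j_e^a)\Big(\nabla_z\tilde V^c(x_e)-\sum_{e'}\big(\nabla_z\theta(x_e-x_{e'})\big)^2O_{e'}^c\Big).$$
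By Cauchy--Schwarz and \eqref{eq:omega}, the absolute value of this is at most $C\|B\|_W[\tilde V^c]+C\eps^2\|B\|_W^2$. Therefore
$$\<\Xi^2\>\le\sum_{e,e'}\theta_{ee'}^2\<O_e^cO^c_{e'}\>+C\eps(\Psi+\|B\|_W^2).$$

For the cross term in \eqref{eq:square}, the second identity in \eqref{eq:vector} gives
$$\<\Xi\,j^c(B)\>=\sum_eB_e\Big\<-V^a(x_e)j^a_e+\sum_{z\in\Lambda_1}\nabla_zV^a(x_e)\,\p^b_{x_e+z}j^c_e\Big\>.$$
Using \eqref{eq:V} again,
$$\<\Xi\,j^c(B)\>\le-\sum_{e,e'}\theta_{ee'}\<O^a_eO^a_{e'}\>+C\eps(\Psi+\|B\|_W^2).$$

\textbf{Step 3. Sum over the axes.}
Insert these bounds in \eqref{eq:square} and sum over the three cyclic triples. The main terms combine with the coefficient $\theta^2-2\theta+1=1-\psi$. Hence
$$\mathcal J(B)\ge(1-C_1\eps)\Psi-C\eps\|B\|^2_W .$$
The coefficient $k^a_{ee'}$ vanishes unless $|x_e-x_{e'}|\le1$. For such pairs, \eqref{eq:m} and \eqref{eq:param} give $|\psi(x_e-x_{e'})-1|\le C\eps$. Thus
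$$\Big|\mathcal K(B)-(1-C_1\eps)\int\mathcal K(B^p)\,\dif\mathfrak m\Big|\le C\eps\|B\|_W^2 .$$
Subtracting proves the proposition.
\end{proof}

\subsection{Vanishing of the stiffness}

We say that $\mathrm S(\Upsilon,R)$ holds if
$$Q(B)\ge-\Upsilon\|B\|^2-R^2\|\nabla B\|^2$$
for all $D$, all boundary spins, and all $B$ supported at distance at least $R$ from $D^c$.

\begin{proposition}\label{prop:stiff}
For every $\kappa\in(0,1)$, the property $\mathrm S(\kappa,R)$ holds with $R=(2s)^{C_\kappa\beta^{10}}$, where $C_\kappa$ depends only on $\kappa$.
\end{proposition}

\begin{proof}
Let $R_0=\beta s^2\delta^{-2}$. Since $Q\ge-\mathcal K$, the bound \eqref{eq:weights} gives $\mathrm S(C\beta,R_0)$. We claim that for $R\ge R_0$ and $0\le\Upsilon\le R^2$,
\begin{equation}\label{eq:step}
\mathrm S(\Upsilon,R)\quad\Longrightarrow\quad\mathrm S\big(\tfrac34\Upsilon+C\eps\beta,\ R^5\big).
\end{equation}

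Apply Proposition \ref{prop:key} with $\ell=R^2$. Suppose first that $\eps/\ell\le|p|\le\eps$. Set
$$u(x)=e^{ip\cdot x}\,\frac{p\cdot B(x)}{i|p|^2},\qquad A=B^p-\dif u .$$
Let $\Pi_p$ be the orthogonal projection of $\R^2$ onto $p^\perp$. Then
$$A=e^{ip\cdot x}(\Pi_p+E_p)B+A',$$
where $E_p$ is a constant matrix with $|E_p|\le C|p|$, and $\|A'\|\le C\|\nabla B\|/|p|$. The discrete gradient is a bounded operator, so
\begin{align*}
\|A\|^2&\le\tfrac54\|\Pi_pB\|^2+C\eps^2\|B\|^2+C|p|^{-2}\|\nabla B\|^2,\\
\|\nabla A\|^2&\le C|p|^2\|B\|^2+C|p|^{-2}\|\nabla B\|^2 .
\end{align*}
By \eqref{eq:null} we have $Q(B^p)=Q(A)$, and we apply $\mathrm S(\Upsilon,R)$ to $A$.

The remaining $p$ have $\mathfrak m$-measure at most $C\eps^2$, by \eqref{eq:m} and Chebyshev's inequality. For these we apply $\mathrm S(\Upsilon,R)$ directly to $B^p$, using $\|\nabla B^p\|^2\le C|p|^2\|B\|^2+C\|\nabla B\|^2$.

The average of $\|\Pi_pB\|^2$ over the direction of $p$ is $\frac12\|B\|^2$. Also $R^2\int|p|^2\dif\mathfrak m\le C\eps$. Integrating in $p$ and using \eqref{eq:weights}, we obtain
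$$-Q(B)\le\big((\tfrac58+C\eps^2)\Upsilon+C\eps\beta\big)\|B\|^2+C\big(R^6\eps^{-2}+\eps\beta s^4\big)\|\nabla B\|^2 .$$
This proves \eqref{eq:step}.

After $k=\lceil\log_{4/3}(1/\eps)\rceil$ iterations we have $\mathrm S(C\eps\beta,R_0^{5^k})$, and $5^k\le5\eps^{-6}$. Take $\eps=c\kappa/\beta$ with $c$ a small absolute constant. Then $\log(1/\delta)\le\beta\eps^{-3}\le C_\kappa\beta^4$, so $5^k\log R_0\le C_\kappa\beta^{10}\log(2s)$.
\end{proof}

In the present setting, $F$ is charged if $\int_{\SU(2)}F(\gamma g)\,\dif\gamma=0$ for all $g$.

\begin{corollary}\label{cor:poly}
There is $R_1\le(2s)^{C\beta^{10}}$ such that, for every bounded charged function $F$ of the spins in $\Lambda_1$ and every integer $\ell\ge1$,
$$\|\E_{\Lambda_\ell}F\|_\infty\le(R_1/\ell)^{20}\|F\|_\infty .$$
The same holds for boxes with any other center.
\end{corollary}

\begin{proof}
Let $\kappa$ be small, let $R$ be as in Proposition \ref{prop:stiff}, and let $n\ge R/\sqrt\kappa+2$ be an integer. Put $D=\Lambda_{4n}\setminus\Lambda_n$ and fix the spins outside $D$. Let $Z(\gamma)$ be the partition function in $D$ after all spins in $\Lambda_n$ are multiplied on the left by $\gamma$.

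Choose $\chi$ equal to $1$ on $\Lambda_{2n}$ and to $0$ outside $\Lambda_{3n}$, with $\|\dif\chi\|\le C$ and $\|\nabla\dif\chi\|\le C/n$. In $Z(e^{t\tau_a}\gamma)$ substitute $g_x\mapsto e^{t\chi(x)\tau_a}g_x$ for $x\in D$. Differentiate twice in $t$ and sum over $a$. By \eqref{eq:XH},
$$\Delta_{\SU(2)}Z(\gamma)=Q(\dif\chi)\,Z(\gamma)\ge-C\kappa Z(\gamma),$$
where $Q$ is computed with the rotated boundary spins. Hence $\int|\nabla Z|^2\le C\kappa\int Z^2$. Let $\bar Z=\int Z\,\dif\gamma$. For small $\kappa$, the Poincar\'e inequality on $\SU(2)$ gives $\|Z/\bar Z-1\|_{L^2}\le C\sqrt\kappa$.

Now let $F$ be a charged function of the spins in $\Lambda_n$. Under $\E_{\Lambda_{4n}}$, condition on the orbit of these spins under simultaneous left multiplication. The conditional expectation of $F$ is
$$\int F(\gamma g)\frac{Z(\gamma)}{\bar Z}\,\dif\gamma=\int F(\gamma g)\Big(\frac{Z(\gamma)}{\bar Z}-1\Big)\dif\gamma .$$
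For a suitable absolute $\kappa$ we conclude that $\|\E_{\Lambda_{4n}}F\|_\infty\le5^{-20}\|F\|_\infty$. The function $\E_{\Lambda_{4n}}F$ is again charged, and it depends only on spins in $\Lambda_{5n}$. Iterating over $n,5n,25n,\dots$ proves the result.
\end{proof}

\section{Expansion in gauge fields}\label{sec:exp}

We now pass from the power law of Corollary \ref{cor:poly} to exponential decay. Heavy squares are allowed from now on. Let
\begin{equation}\label{eq:L}
L\in8\N,\qquad L\ge(2s)^{C_*\beta^{10}},
\end{equation}
where $C_*$ is a sufficiently large absolute constant.

We call the $L$-squares \emph{blocks}. A \emph{link} is a pair of adjacent blocks, and its position $z$ is the midpoint of their interface. Given $r$, a link is \emph{good} if $z$ is at distance more than $3L$ from $\Lambda_r$ and all $s$-squares meeting $z+[-2L,2L]^2$ are light. Otherwise it is \emph{bad}. Links are \emph{separated} if their mutual distances are at least $10L$. There is an absolute constant $C_2$ such that any $k$ links contain at least $k/C_2$ separated ones.

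\begin{proposition}\label{prop:exp}
Let $F$ be a bounded charged function of the spins in $\Lambda_r$. Let $n\ge1$ and $R\ge(n+5)L$. Suppose that every connected set of $n$ links touching the block of the origin contains at least $n/2$ good links. Then
$$\|\E_{\Lambda_R}F\|_\infty\le e^{-n}\|F\|_\infty .$$
\end{proposition}

\subsection{Gauge fields of small curvature}

A \emph{corner} is a plaquette whose four vertices lie in four different blocks. Let $u$ be a gauge field on the lattice of blocks. We call it \emph{admissible} if its holonomy around each corner is different from $-1$.

\begin{lemma}\label{lem:spread}
To each admissible $u$ one can associate a gauge field $U(u)$ on $\Z^2$ with the following properties.
\begin{enumerate}
\item[(i)] $U(1)=1$, and $U(u^\gamma)=U(u)^\gamma$ whenever $\gamma$ is constant on blocks.
\item[(ii)] Every plaquette holonomy of $U(u)$ is within $CL^{-2}$ of $1$.
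\item[(iii)] Let one link variable move along a minimizing geodesic, with $u$ staying admissible. Then $U(u)$ changes only within distance $L$ of that link, and $\sum_e\int|\dot U_e|\,\dif t\le CL$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U^0_{xy}=u_{\mathbf b\mathbf b'}$ if $x,y$ lie in different blocks $\mathbf b,\mathbf b'$, and let $U^0_{xy}=1$ otherwise. This field is flat except at the corners. We spread out the flux of each corner $\mathbf c$.

Let $S$ be the square of $(L/2)^2$ sites centered at $\mathbf c$. These squares are disjoint for different corners. For $x\in S$, let $\omega_x$ be the principal logarithm of the counterclockwise holonomy of $u$ around $\mathbf c$, based at the block of $x$. Then $U^0_{xy}\omega_yU^0_{yx}=\omega_x$ on the edges of $S$.

Join $\mathbf c$ by a shortest dual path to each plaquette of $S$, and average the corresponding unit flows. This gives a real antisymmetric function $\zeta$ on the interior edges of $S$, with $\sum|\zeta|\le CL$. Its curl is $\varrho-1_{\mathbf c}$, where $\varrho$ is the uniform probability on the plaquettes of $S$. On the edges of $S$ put
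$$U_{xy}=e^{\zeta_{xy}\omega_x}U^0_{xy},$$
and put $U=U^0$ on all edges that lie in none of these squares.

The holonomy of a plaquette of $S$, based at $x$, is then $e^{\varrho\,\omega_x}$. All other holonomies are trivial. This gives (ii). Property (i) holds because the logarithm commutes with conjugation.

In (iii), each affected corner holonomy $w(t)$ describes an arc of a great circle in $\SU(2)=S^3$. It suffices to show that $\log w(t)$ has bounded total variation. In quaternions, write $w=\cos\vartheta+\mathbf n\sin\vartheta$, so that $\log w=\vartheta\mathbf n$. If the circle contains $1$, the logarithm is affine along the arc. Otherwise $\vartheta$ has at most two intervals of monotonicity on the circle, and $\mathbf n$ runs once around a great circle of $S^2$. In both cases the variation is at most $2\pi+2\pi^2$.
\end{proof}

Let $j^{U,a}_e$ be the derivative of $H^U$ along $U_e\mapsto e^{t\tau_a}U_e$. Let $\E^U_D$ be the Gibbs expectation for $H^U$.

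\begin{lemma}\label{lem:current}
Let $U$ satisfy Lemma \ref{lem:spread}(ii), let $e$ be within distance $L$ of a good link, and let $\ell=\lfloor L^{1/10}\rfloor$. Then $\|\E^U_{x_e+\Lambda_\ell}\,j_e^{U,a}\|_\infty\le L^{-3/2}$.
\end{lemma}

\begin{proof}
Only plaquettes meeting $x_e+\Lambda_\ell$ are involved. We may set the other $h_x$ and $W_x$ to zero, and then all $s$-squares are light.

By \eqref{eq:gauge}, a gauge transformation only changes the boundary spins and rotates the vector $j^U_e$. In an axial gauge, $|U-1|\le C\ell L^{-2}$ on $x_e+\Lambda_{\ell+2}$. Since $s\le\ell$ and $W_e\le2\beta s^2$,
$$|H^U-H|\le C\beta\ell^3L^{-2},\qquad|j_e^{U,a}-j_e^a|\le C\beta s^2\ell L^{-2}.$$
The function $j^a_e$ is charged, because it transforms as a vector. By Corollary \ref{cor:poly}, the expectation in question is at most
$$C\beta s^2\big((R_1/\ell)^{20}+\beta\ell^3L^{-2}\big).$$
This is at most $L^{-3/2}$ by \eqref{eq:L}.
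\end{proof}

\subsection{Proof of Proposition \ref{prop:exp}}

Fix the spins outside $\Lambda_R$, and put
$$\mathcal Z_F(u)=\int F\,e^{-H^{U(u)}}\prod_{x\in\Lambda_R}\dif g_x .$$
We have to bound $\mathcal Z_F(1)/\mathcal Z_1(1)$. For a link variable, let $\mathsf I$ be evaluation at $1$, let $\mathsf M$ be the Haar mean, and let $\mathsf D=\mathsf I-\mathsf M$. Initially all links carry $\mathsf I$.

\textbf{Step 1. Exploration.}
We grow a cluster of blocks, starting from the block of the origin. Fix an ordering of the links. At each step, examine the first unexamined link that joins the cluster to a block outside it.
\begin{itemize}
\item If the link is bad, declare it open and keep $\mathsf I$ on it.
\item If the link is good, split the current term using $\mathsf I=\mathsf M+\mathsf D$. Declare the link closed in the first new term and open in the second.
\end{itemize}When a link is opened, add its other block to the cluster. Stop when $n$ links have been opened, or when no link is left to examine. At most $4n$ links are examined, so this writes $\mathcal Z_F(1)$ as a sum of at most $2^{4n}$ terms.

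Consider a term with fewer than $n$ open links. Every link leaving its cluster carries $\mathsf M$. Links between blocks meeting $\Lambda_r$ are bad, so the cluster covers $\Lambda_r$. It is also contained in $\Lambda_R$.

Apply the gauge transformation equal to a constant $\gamma$ on the cluster and to $1$ elsewhere. It conjugates the variables of the internal links, which preserves $\mathsf I$, $\mathsf M$ and $\mathsf D$. It translates the variables of the links leaving the cluster, which preserves $\mathsf M$. By \eqref{eq:gauge} and Lemma \ref{lem:spread}(i), the term is therefore unchanged when $F(g)$ is replaced by $F(\gamma g)$. Averaging over $\gamma$ shows that it vanishes.

\textbf{Step 2. Estimate of the remaining terms.}
In any other term, the open links form a connected set of $n$ links touching the block of the origin. So at least $n/2$ of them carry $\mathsf D$. Select $k\ge n/(2C_2)$ separated links among these. On the other links that carry $\mathsf D$, expand $\mathsf D=\mathsf I-\mathsf M$, which produces at most $2^n$ terms. On a selected link use
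$$\mathsf Df=-\int_{\SU(2)}\dif v\int_0^1\frac{\dif}{\dif t}f(e^{t\log v})\,\dif t .$$

At most $4n$ link variables now differ from $1$, and all of them belong to good links. We can switch them on one at a time along geodesics, with the selected links last. For almost all values of the Haar variables, these paths are admissible. Indeed, each corner meets at most one selected link, and a geodesic from $1$ to a Haar distributed point almost surely misses any given point other than $1$.

By Lemmas \ref{lem:spread}(iii) and \ref{lem:current}, switching on one link changes $\log\mathcal Z_1$ by at most
$$\eta:=CL\cdot L^{-3/2}.$$
Hence $\mathcal Z_1(u)\le e^{4n\eta}\mathcal Z_1(1)$ for all the fields $u$ that occur.

Let $t_1,\dots,t_k$ be the parameters of the selected links. No plaquette term depends on two of them. Therefore, with $U=U(u)$,
$$\p_{t_1}\cdots\p_{t_k}\mathcal Z_F(u)=(-1)^k\,\mathcal Z_1(u)\,\E^U_{\Lambda_R}\Big(F\prod_{i=1}^k\p_{t_i}H^U\Big).$$
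Each $\p_{t_i}H^U$ is a linear combination of currents $j^{U,a}_e$, with coefficients bounded by $C|\p_{t_i}U_e|$. Expand the product. In each resulting term, the $k$ boxes $x_e+\Lambda_\ell$ lie in $\Lambda_R$, avoid $\Lambda_r$, and are far from each other. Conditionally on the other spins they are independent. So Lemma \ref{lem:current} bounds the expectation of $F$ times the $k$ currents by $L^{-3k/2}\|F\|_\infty$. Summing over edges and integrating over the $t_i$ gives a further factor $(CL)^k$.

Altogether,
$$|\E_{\Lambda_R}F|\le2^{5n}e^{4n\eta}\eta^{n/(2C_2)}\|F\|_\infty .$$
This is at most $e^{-n}\|F\|_\infty$ if $C_*$ is large enough. \qed

\section{Long distance behavior of correlations}\label{sec:proofs}

We first reduce the general group to $\SU(2)$.

\begin{lemma}\label{lem:group}
There are homomorphisms $\iota_1,\dots,\iota_k:\SU(2)\to G$ such that every bounded $G$-charged $F$ can be written as $F=\sum_iF_i$. Here $F_i$ is charged for $\iota_i$, it has the same localization as $F$, and $\|F_i\|_\infty\le C_G\|F\|_\infty$.
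\end{lemma}

\begin{proof}
Take the homomorphisms associated with the simple roots. Their images generate $G$. Let $\pi_i$ be the averaging operator for $\iota_i$, and let $\pi=\pi_1\cdots\pi_k$.

For large $n$ the product map $(\SU(2)^k)^n\to G$ is surjective. It is real analytic, so it is a submersion almost everywhere, and $\pi^n$ is given by a density on $G$. Since $G$ is compact and connected, a higher power of $\pi$ has a density bounded below by a positive constant. Hence $\|\pi^nF\|_\infty$ decays geometrically for charged $F$. Finally,
$$F=(1-\pi)\sum_{n\ge0}\pi^nF=\sum_{i=1}^k(1-\pi_i)\,\pi_{i+1}\cdots\pi_k\sum_{n\ge0}\pi^nF ,$$
which is the required decomposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lattice}]
By Lemma \ref{lem:group} we may assume $G=\SU(2)$. Group the sites into squares of side $2\rho+1$, and regard each square as one spin with the diagonal action. Each term of $H$ then involves only one plaquette of new spins. The derivative bound becomes $\beta'=C\beta$, with $C$ depending on $G$ and $\rho$. It suffices to treat a box $D$ of new spins, because we may condition on the remaining sites.

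For fixed $\sigma$, the functions $g\mapsto h_x(g\sigma)$ define a model as in Section \ref{sec:ibp}. Let
\begin{equation}\label{eq:quench}
\bar F(\sigma)=\frac{\int F(g\sigma)e^{-H(g\sigma)}\prod_{x\in D}\dif g_x}{\int e^{-H(g\sigma)}\prod_{x\in D}\dif g_x},\qquad g_x=1\text{ for }x\notin D .
\end{equation}
The a priori measure and the function $\bar F$ are invariant under $\SU(2)^D$. Hence $\E_DF=\E_D\bar F$.

Apply Proposition \ref{prop:exp} to \eqref{eq:quench}, with $s=1$, with $\beta'$ in place of $\beta$, and with the smallest $L$ allowed by \eqref{eq:L}. All $1$-squares are light, so there are at most $C(1+r/L)^2$ bad links. The hypothesis therefore holds once $n$ exceeds twice this number. We obtain exponential decay with rate at least $1/((2\rho+1)L)\ge\exp(-C_0\beta^{10})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
First let $F$ and $F'$ be bounded. By Lemma \ref{lem:group} we may assume that $F$ is charged for $\SU(2)$. We may also assume that $R$ is large in terms of $r$. In the representation of Lemma \ref{lem:rep}, $F$ depends only on the $\xi_x$ with $x\in\Lambda_{r+1}$. The function $F'$ does not depend on the $\xi_x$ with $x\in D:=\Lambda_{R-2}$.

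Define $\bar F(\xi)$ by \eqref{eq:quench}. By Fubini's theorem we may use the smooth version \eqref{eq:finite} of the interaction there. Since $\mathbf P$ is invariant under $\SU(2)^D$,
$$\int FF'\,\dif\nu_M=\int\bar FF'\,\dif\nu_M .$$

Take $\beta$ from Corollary \ref{cor:heavy}, and let $s=\lceil(\log L)^{2/\varsigma}\rceil$. Then \eqref{eq:L} holds for all large $L\in8\N$. Put $n=\lfloor(R-2)/L\rfloor-5$. Proposition \ref{prop:exp} gives $|\bar F|\le e^{-n}\|F\|_\infty$, unless some connected set of $n$ links at the origin contains more than $n/2$ bad links.

For $n\ge n_0(r)$, such a set contains at least $n/4$ links that are bad because of a heavy square. At least $n/(4C_2)$ of these are separated, and separated links have disjoint heavy squares. There are at most $C^n$ choices of the connected set and the subset. By Corollary \ref{cor:heavy}, the exceptional event has probability at most
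$$C^n\big(CL^2e^{-(\log L)^2}\big)^{n/(4C_2)}\le e^{-n},$$
once $L$ is fixed large enough, independently of $r$ and $M$. Thus
$$\Big|\int FF'\,\dif\nu_M\Big|\le C_re^{-R/L}\|F\|_\infty\|F'\|_\infty .$$

Let $\pi_G$ be the average over $G$. We have shown that the bilinear form $\int(F-\pi_GF)F'\,\dif\nu_M$ has norm at most $C_re^{-R/L}$ on $L^\infty\times L^\infty$. Its norm on $L^2\times L^2$ is at most $1$. Riesz--Thorin interpolation gives \eqref{eq:main} with $m=1/(2L)$.

By Lemma \ref{lem:exp}, the estimate passes to $\nu$ for polynomial observables. The exponential moments also show that polynomials are dense in the Osterwalder--Schrader Hilbert space. Let $F$ be a charged polynomial localized at positive times. The Laplace transform of its spectral measure is $O(e^{-mt})$, so that measure is supported in $[m,\infty)$. Such vectors are dense in the orthogonal complement of the invariant ones. The last statement is the case $G=\mathrm{SO}(N)$, $F=\Phi_i(f)$.
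\end{proof}

The remaining proof uses the inequalities of Ginibre \cite{Gin70}, in the way they were applied to three and four components by Dunlop \cite{Dun76} and Campbell--Chayes \cite{CC98}. We need the following form. Consider a ferromagnet with spins $\varphi_x=r_xe^{i\vartheta_x}$ and rotation invariant single-site measures, which may depend on the site. Then the functions $\prod_xr_x^{n_x}\cos(\sum_xk_x\vartheta_x)$, with integers $n_x\ge0$ and $k_x$, have nonnegative expectations and covariances. For real spins with even single-site measures, the same holds with $\vartheta_x\in\{0,\pi\}$, by Griffiths' inequalities.

\begin{proof}[Proof of Theorem \ref{th:gap}]
For a finite list $A$ of nonnegative test functions, write $\Phi_i^A=\prod_{f\in A}\Phi_i(f)$. By linearity it suffices to treat
$$F_1=F=\prod_i\Phi_i^{A_i},\qquad F_2=F'_x=\prod_i\Phi_i^{B_i}.$$
Let $A$ and $B$ range over the sublists of all test functions in $F_1$ and in $F_2$, respectively, and put
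$$\eta=\max_{A,B}|\Cov(\Phi_1^A-\Phi_3^A,\Phi_1^B)| .$$
The observable $\Phi_1^A-\Phi_3^A$ is charged, so under $\nu$ we have $\eta\le Ce^{-m|x|}$. It therefore suffices to prove
\begin{equation}\label{eq:sqrt}
|\Cov(F_1,F_2)|\le C\sqrt\eta,
\end{equation}
with $C$ depending only on the degrees and on finitely many moments of the smeared fields. We prove this for the nearest neighbor lattice approximations of $\nu_M$. Their moments converge to those of $\nu_M$ \cite{GRS76,GJ87}, so \eqref{eq:sqrt} passes to $\nu_M$ and then to $\nu$.

\textbf{Step 1. Monotonicity.}
Put $\varphi=\Phi_1+i\Phi_2$ and $\varphi'=\Phi_3+i\Phi_4$, where $\Phi_4=0$ if $N=3$. Let a bar denote conditional expectation given $r=(|\varphi'_y|)_y$. Given $r$, the field $\varphi$ and the angles of $\varphi'$ are independent ferromagnets. The field $\varphi$ is coupled to $r$ only through the potential $\frac\lambda2r_y^2|\varphi_y|^2$.

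An \emph{elementary function} of $\varphi$ is the real part of a product of factors $\varphi(f)$, or their complex conjugates, with $f\ge0$. Let $u$ be an elementary function of $\varphi$, and $v$ one of $\varphi'$. Ginibre's inequalities show that $\bar u$ is decreasing in $r$ and $\bar v$ is increasing in $r$. They also show that the logarithms of both conditional partition functions have nonnegative mixed derivatives in $r$. So the law of $r$ satisfies the FKG lattice condition, and it is positively associated.

It follows that
$$\Cov(u_1,u_2)\ge0,\qquad\Cov(v_1,v_2)\ge0,\qquad\Cov(u,v)\le0$$
for all such functions. Now $2^{|A|}\Phi_1^A$ is the sum of all elementary functions of $\varphi$ with list $A$, and likewise for $\Phi_3^A$ and $\varphi'$. By these signs and the symmetry between the components, every covariance between an elementary function with a list $A$ and one with a list $B$ is at most $C\eta$ in absolute value.

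\textbf{Step 2. Odd monomials.}
Suppose that some $|A_i|$ or $|B_i|$ is odd. By symmetry, let it be $|A_1|$. Then $F_1$ and $\Phi_1^{A_1}$ have mean zero. Condition on everything except the signs of $\Phi_1$, and let $T$ be the conditional expectation of $\Phi_1^{A_1}\Phi_1^{B_1}$. Then $T\ge0$ by Griffiths' inequality, and $\E T\le\eta$ by Step 1. For any random variable $X$,
\begin{equation}\label{eq:CS}
|\E(TX)|\le(\E T)^{1/2}\big(\E(TX^2)\big)^{1/2}.
\end{equation}
Taking $X$ to be the product of the remaining factors gives \eqref{eq:sqrt}.

\textbf{Step 3. Even monomials.}
If all $|A_i|$ and $|B_i|$ are even, then each $F_k$ is a linear combination of products $u_kv_k$ of elementary functions. By conditional independence,
$$\overline{u_1v_1u_2v_2}=(\bar u_1\bar u_2+T)(\bar v_1\bar v_2+T'),$$
where $T,T'\ge0$ are the conditional covariances. Association gives $\Cov(\bar u_1,\bar u_2)\ge0$, so $\E T\le\Cov(u_1,u_2)\le C\eta$. The same holds for $T'$. By \eqref{eq:CS}, the terms containing $T$ or $T'$ contribute at most $C\sqrt\eta$.

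It remains to bound $\Cov(\bar u_1\bar v_1,\bar u_2\bar v_2)$. The functions $S_k=\bar v_k-\bar u_k$ are increasing in $r$, and $\Cov(S_1,S_2)\le C\eta$. Truncate $\bar u_k$ and $\bar v_k$ to $[-t,t]$, and let $Y_k$ be the product of the two truncations. Both $tS_k+Y_k$ and $tS_k-Y_k$ are increasing. Hence association gives, as in \cite{New80},
$$|\Cov(Y_1,Y_2)|\le t^2\Cov(S_1,S_2)\le Ct^2\eta .$$
By the moment bounds, the truncation changes the covariance by at most $Ct^{-2}$. Optimizing over $t$ proves \eqref{eq:sqrt}.

The spectral statement follows from the density of polynomials, as in the previous proof.
\end{proof}

\appendix

\section{The cutoff function}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:cutoff}]
Let $b_0$ be the normalized self-convolution of a nonnegative smooth radial bump. We arrange that $b_0$ is supported in the unit disc. It satisfies
$$b_0(0)=1,\qquad 0\le b_0\le1,\qquad\hat b_0\ge0,\qquad 1-b_0(x)\ge c\min(|x|^2,1),$$
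where $|x|$ is the Euclidean norm in this appendix. Put
$$b=(1-\delta)b_0(\cdot/\ell),\qquad\theta=1-(1-b)^\alpha,\qquad w=-\log(1-b).$$
Then $\psi=1-(1-b)^{2\alpha}$, and we have the expansions
$$\theta=\sum_{n\ge1}c_n(\alpha)b^n,\qquad\psi=\sum_{n\ge1}c_n(2\alpha)b^n,\qquad w=\sum_{n\ge1}\frac{b^n}n,\qquad c_n(\alpha)=\frac\alpha n\prod_{i=1}^{n-1}\Big(1-\frac\alpha i\Big).$$
Each $b^n$ has a nonnegative Fourier transform, so $\mathfrak m\ge0$. The three claims in \eqref{eq:m} follow from
$$\psi(0)=1-\delta^{2\alpha},\qquad|\Delta\psi(0)|\le C\delta^{-1}\ell^{-2},\qquad\|\psi\|_{L^1}\le\pi\ell^2 .$$

For $\alpha\le1/4$ we have $c_n(2\alpha)\le2\alpha/n$ and
$$\frac{c_n(\alpha)^2}{c_n(2\alpha)}=\frac\alpha{2n}\prod_{i=1}^{n-1}\Big(1+\frac{\alpha^2/i^2}{1-2\alpha/i}\Big)\le\frac\alpha n .$$
The first bound gives $\hat\psi\le2\alpha\hat w$. The second, together with Cauchy--Schwarz in $n$, gives $\hat\theta^{\,2}\le\alpha\hat w\hat\psi$. Since $\theta^2=2\theta-\psi$, the estimate \eqref{eq:dom} will follow from
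$$(|p|^2+s^4|p|^6)\,\hat w(p)\le\|\Delta w\|_{L^1}+s^4\|\Delta^3w\|_{L^1}\le C .$$

The last term is at most $C(s/\ell)^4\delta^{-6}\le C$, because $1-b\ge\delta$. The norm $\|\Delta w\|_{L^1}$ is scale invariant in two dimensions, so we may take $\ell=1$ there. Write $1-b=f(t)$ with $t=|x|^2$. On $[0,1]$, uniformly in $\delta$, the function $f$ has two bounded derivatives and satisfies
$$f\ge c(\delta+t),\qquad f-tf'=\delta+O(t^2).$$
Therefore
$$|\Delta w|=\frac{4\,|f'(f-tf')+tff''|}{f^2}\le\frac{C\delta}{(\delta+t)^2}+C .$$
The integral of the right side over $t\in[0,1]$ is bounded uniformly in $\delta$.
\end{proof}

\end{document}
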